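# The Most Informative Measurement: A Quantum Courtade–Kumar Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two parties share $n$ EPR pairs, and each qubit of the second party passes through a depolarizing channel with correlation $\rho=1-2p$. The first party performs a two-outcome measurement jointly on all of its qubits. We prove that the outcome has at most $1-h_2(p)$ bits of Holevo information with the second party's qubits. This holds for every $n$, every noise level and every measurement, including biased and entangled ones. For $0<\rho<1$, only projective measurements of a single qubit attain the bound.

Diagonal measurements recover the recently proved Courtade–Kumar inequality. Its existing proofs sort the Boolean cube or restrict to subcubes, and neither operation is available for an entangled measurement. We use instead a weighted Poincaré inequality on the spectrum of the noisy observable, together with an operator gradient bound. The argument is short even in the classical case, and it also gives the sharp bound for fermionic noise.

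## I. Introduction

Let $X$ be uniform on the Boolean cube, and let $Y$ be its image under a binary symmetric channel with crossover probability $p\le 1/2$. Courtade and Kumar [1] conjectured that $I(f(X);Y)\le 1-h_2(p)$ for every Boolean $f$, where $h_2$ is the binary entropy. This is now a theorem [2]–[7].

The question has a quantum form that contains the classical one. Alice and Bob share $n$ EPR pairs. Each of Bob's qubits $B_1,\dots,B_n$ is independently replaced by a maximally mixed qubit with probability $2p$. Alice applies an arbitrary two-outcome measurement to her qubits and obtains a bit $C$. We prove that, in bits,
$$
I(C;B_1\cdots B_n)\le 1-h_2(p). \tag{1}
$$
Equivalently, however the maximally mixed state is written as a mixture of two states, their average entropy after local depolarization is at least $n-1+h_2(p)$.

If Alice measures every qubit in the standard basis and reports $f(X)$, then (1) is exactly the Courtade–Kumar inequality. In general she may choose bases adaptively or project onto an entangled subspace. Inequality (1) says that this never helps, even if Bob keeps his whole quantum state.

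### A. Related Work

The classical conjecture was settled concurrently by several groups. Mahdavifar and Beirami [2] and Ky and Tran [3] use monotone compression and entropy production. Chen et al. [4] prove a Bellman inequality for joining two subcubes. Kramer and Saglam [5] give a short induction on the dimension. OpenAI obtained a sharp contraction theorem [6] and the stronger Hellinger inequality [7]; the latter combines dimension induction with a calibrated semigroup energy estimate. Yu [8] then proved the Li–Médard conjecture. These results concern classical functions. Their use of compression or restriction presupposes a product eigenbasis.

Montanaro and Osborne [9] initiated the analysis of quantum Boolean functions and proved hypercontractivity for depolarizing noise; see also [10], [11]. The resulting logarithmic Sobolev inequality bounds the left side of (1) by $(1-2p)^2$. We know of no earlier improvement on this bound for general measurements.

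Several ingredients below are borrowed. Differentiating the information along the noise semigroup is the method of Chen, Gohari and Nair [12]. From [2] we take the angular variable, the principle that a nonnegative gap must grow, and the combination of a quadratic entropy minorant with entropy contraction. The gradient argument descends from Ledoux's proof of Buser's inequality [13], which has discrete and quantum relatives in [14], [15]. The classical case of Lemma 1 appears in [16].

### B. Contributions and Organization

The main result is Theorem 9, which proves (1) and determines the cases of equality.

Section II expresses the information through the spectrum of a noisy observable. Section III supplies the tools that replace compression and induction. Their starting point is that the squared gradient of a degree-one qubit observable is a multiple of the identity. This gives a Poincaré inequality with an arbitrary spectral weight (Lemma 2), and hence a bound on entropy production that is exact for single-qubit measurements (Lemma 4).

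Section IV treats three ranges of $v=\sqrt{1-\rho^2}$. Proposition 6 is a direct bound for $v\le1/8$. Propositions 7 and 8 are growth statements for $1/8\le v\le7/10$ and $v\ge7/10$. Section V assembles them, and Section VI gives the fermionic theorem. The appendices contain the scalar estimates. No form of the classical Courtade–Kumar inequality is assumed.

## II. Preliminaries

### A. Notation

From now on logarithms are natural. For $|u|\le1$ put
$$
\phi(u)=\tfrac{1+u}2\log(1+u)+\tfrac{1-u}2\log(1-u)=\Phi(u^2),\qquad
\Phi(x)=\sum_{k\ge1}\frac{x^k}{2k(2k-1)},
$$
and let $h=\log2-\phi$ and $g=\phi'=\operatorname{atanh}$.

Let $\tau=2^{-n}\operatorname{Tr}$, let $\operatorname{Var}M=\tau M^2-(\tau M)^2$, and let $\|\cdot\|$ be the operator norm. Let $E_i$ replace the $i$th tensor factor by its normalized trace, and set
$$
D_i=\mathrm{id}-E_i,\qquad \mathcal L=\sum_iD_i,\qquad T_\rho=\prod_i(E_i+\rho D_i).
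$$
Thus $T_\rho$ is local depolarizing noise.

A two-outcome measurement is a pair $(1\pm F)/2$ with $F$ Hermitian and $\|F\|\le1$. Write $m=\tau F$ and $U=T_\rho F$. The outcomes have probabilities $(1\pm m)/2$, and Bob's conditional states are the transposes of $2^{-n}(1\pm U)/(1\pm m)$. The Holevo information is therefore
$$
I_F(\rho)=\tau\phi(U)-\phi(m).
$$
We call $F$ *sharp* if $F^2=1$. A *dictator* is a sharp traceless observable acting on one qubit. Dictators have $I_F(\rho)=\phi(\rho)$.

For $0<y\le1$ and $u=\sqrt{1-y^2}$, define
$$
H(y)=h(u),\qquad \kappa(y)=\frac{g(u)}u=\int_0^{\pi/2}\frac{dt}{y+\cos t},
$$
$$
R(y)=\frac{1+y}2\,\kappa(y)=\frac\pi4+\frac12\int_0^{\pi/2}\frac{1-\cos t}{y+\cos t}\,dt .
$$
Differentiation gives
$$
H'=y\kappa,\qquad H''=\frac{\kappa-1}{1-y^2}=\int_0^{\pi/2}\frac{\cos t\,dt}{(y+\cos t)^2},\qquad \kappa'=yH''-\frac1y. \tag{2}
$$
We use three consequences.

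- **(F1)** $H$ increases from $H(0)=0$, and $H'(1)=1$. The function $H''$ is convex, decreasing and at least $1/3$.
- **(F2)** $\kappa(y)$ decreases, while $\kappa(y)+\log y$ increases.
- **(F3)** $R$ decreases to $R(1)=1$, and $yR(y)$ is concave. For $c\le\pi/4$ the function $1/(R-c)$ is concave, being a weighted harmonic mean of positive affine functions.

Throughout, $v=\sqrt{1-\rho^2}$, $\Theta=\arcsin U$ and $V=\cos\Theta=\sqrt{1-U^2}$. Then
$$
\phi(\rho)-\tau\phi(U)=\tau H(V)-H(v),\qquad \rho g(\rho)=2(1-v)R(v). \tag{3}
$$

### B. Pauli Expansion and Entropy Flow

Let $M^{=k}$ be the part of $M$ spanned by Pauli strings of weight $k$. On this part, $\mathcal L$ acts as $k$ and $T_\rho$ acts as $\rho^k$. Put $W_k=\tau[(F^{=k})^2]$, so that $W_0=m^2$.

Let $\sigma$ range over the $3n$ single-qubit Pauli matrices. The map $E_i$ averages over conjugation by the identity and the three Paulis on qubit $i$. Hence Hermitian $M,N$ satisfy
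$$
\tau(M\mathcal LN)=\frac18\sum_\sigma\tau\big([\sigma,M]^*[\sigma,N]\big). \tag{4}
$$
Fix an orthonormal eigenbasis of $U$ with eigenvalues $u_j$, and put $\omega_{jl}=2^{-n-3}\sum_\sigma|\sigma_{jl}|^2$. For real functions $a,b$, identity (4) becomes
$$
\tau\big(a(U)\mathcal L\,b(U)\big)=\sum_{j,l}\omega_{jl}\,\big(a(u_j)-a(u_l)\big)\big(b(u_j)-b(u_l)\big). \tag{5}
$$
If $|m|<1$ and $0<\rho<1$, then $\|U\|<1$ and
$$
A(U):=\rho I_F'(\rho)=\tau\big(g(U)\mathcal LU\big). \tag{6}
$$

We quote the qubit logarithmic Sobolev inequality [9]–[11]: for $M\succeq0$,
$$
\tau(M^2\log M^2)-\tau M^2\,\log\tau M^2\le2\tau(M\mathcal LM). \tag{7}
$$
Apply it to $\sqrt{1\pm U}$, and use (5) with $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$. This gives $A(U)\ge2I_F(\rho)$, so
$$
I_F(\rho)/\rho^2\ \text{ is nondecreasing in }\rho. \tag{8}
$$

### C. Sharp Measurements

If $F$ is sharp, then $\sum_kW_k=1$. If moreover $W_1=1$, then $F$ is a sum of traceless single-qubit terms. The cross terms in $F^2=1$ must vanish, so $F$ is a dictator.

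**Lemma 1 (Bias costs degree-one weight).** *If $F$ is sharp, then $W_1\le1-|m|$.*

*Proof.* The map $F\mapsto\widetilde F=\sigma_y^{\otimes n}F^{\mathsf T}\sigma_y^{\otimes n}$ preserves the spectrum and multiplies $F^{=k}$ by $(-1)^k$. Thus $W_1\le(1-\tau(F\widetilde F))/2$. The inequalities $\tau[(1\pm F)(1\pm\widetilde F)]\ge0$ give $\tau(F\widetilde F)\ge2|m|-1$. ∎

In Sections III and IV we assume that $F$ is sharp, $0\le m<1$, $W_1<1$ and $0<\rho<1$.

## III. Spectral Edges and Operator Gradients

### A. A Weighted Poincaré Inequality

**Lemma 2 (Weighted Poincaré inequality).** *Let $w$ and $\eta\succ0$ be real functions of $U$, with eigenvalues $w_j$ and $\eta_j$. If $c>0$ and $\tau\eta\le1/c$, then*
$$
\sum_{j,l}\omega_{jl}\Big(c+\frac2{\eta_j+\eta_l}\Big)(w_j-w_l)^2\ge2c\operatorname{Var}w .
$$

*Proof.* Put $N=w^{=1}$. On one qubit, $[\sigma_a,b\cdot\vec\sigma]=2i(e_a\times b)\cdot\vec\sigma$. It follows that
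$$
\frac18\sum_\sigma[\sigma,N]^*[\sigma,N]=(\tau N^2)\,1. \tag{9}
$$
Expand $\tau N^2=\tau(N\mathcal Lw)$ by (4) in the eigenbasis of $U$. Apply Cauchy–Schwarz with weights $(\eta_j+\eta_l)/2$. The moduli $|[\sigma,N]_{jl}|$ are symmetric in $j,l$, so (9) gives
$$
(\tau N^2)^2\le\tau\eta\cdot\tau N^2\cdot\sum_{j,l}\omega_{jl}\frac{2(w_j-w_l)^2}{\eta_j+\eta_l}.
$$
The last sum is therefore at least $c\,\tau N^2$. Add to this the spectral bound $c\,\tau(w\mathcal Lw)\ge2c\operatorname{Var}w-c\,\tau N^2$. ∎

### B. The Angular Edge Bound

We set $R(y)=+\infty$ for $y\le0$.

**Lemma 3 (Edge bound).** *Let $|\alpha|,|\alpha'|<\pi/2$ and $|\theta|\le\pi/2$. Put $u=\sin\alpha$ and $w=2\sin\frac{\alpha-\theta}2$, and define $u',w'$ likewise. Let $y$ be the average of $\cos(\alpha-\theta)$ and $\cos(\alpha'-\theta)$. Then*
$$
(u-u')\big(g(u)-g(u')\big)\ge\min\Big\{R(y),\frac2{1+y}\Big\}(w-w')^2 .
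$$

*Proof.* Assume $d=(\alpha-\alpha')/2>0$, and put $s=(\alpha+\alpha')/2$. Then
$$
u-u'=2\cos s\sin d,\qquad g(u)-g(u')=2g(\sin d/\cos s).
$$
Write $t=\cos d$ and $z=\cos(s-\theta)$, so that $y=tz$. Since $g(x)/x$ increases, the left side of the claim is at least $4(1-t^2)\kappa(t)$. Also $(w-w')^2=4(1+z)(1-t)$. The quotient of these two expressions is $2R(t)/(1+z)$.

If $z\le0$, then $z\le y$ and $R(t)\ge1$, which suffices. If $z>0$, let $\lambda$ be the minimum in the statement. We need $2tR(t)\ge\lambda(t+y)$ for $t\in[y,1]$. This holds at $t=y$ and at $t=1$, and $tR(t)$ is concave by (F3). ∎

**Lemma 4 (Entropy production).** *Let $|\theta|\le\pi/2$ and $w=2\sin\frac{\Theta-\theta}2$. Then*
$$
A(U)\ge R(v)\operatorname{Var}w
$$
*in each of the following cases:*

*(a) $v\ge7/10$ and $\tau\cos(\Theta-\theta)\le v$;*

*(b) $1/8\le v\le7/10$, $\theta=0$ and $\tau\phi(U)\ge\phi(\rho)$.*

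*Proof.* Put $c=R(v)/2$. Since $R(1/8)<1.57$, we have $1/2\le c<\pi/4$. Define
$$
\eta_0(y)=\frac1c+\frac{|R'(v)|}{c^2}(y-v),\qquad \eta_1(y)=\frac{1+y}{2-c(1+y)}.
$$
The line $\eta_0$ is tangent to $1/(R-c)$ at $v$, so by (F3) it lies above that function on $(0,1]$.

In case (a), take $\eta=\eta_0$ on $(-1,1]$. In case (b), take
$$
\eta(y)=\frac1c+\frac{|R'(v)|}{c^2}\cdot\frac{H(y)-H(v)}{H'(v)}\quad\text{on }[0,1].
$$
In both cases $\eta$ is convex, $\eta\ge\eta_0$ and $\tau\eta(\cos(\Theta-\theta))\le1/c$. Lemma 11 in Appendix A shows that $\eta\ge\eta_1>0$. Hence
$$
\min\{R(y),2/(1+y)\}\ge c+1/\eta(y).
$$
Expand $A(U)$ by (5) and apply Lemma 3 to each term. Convexity gives $\eta(y)\le(\eta_j+\eta_l)/2$, where $\eta_j$ are the eigenvalues of $\eta(\cos(\Theta-\theta))$. Lemma 2 completes the proof. ∎

### C. The Gradient Bound

For Hermitian $M$, define
$$
\Sigma(M)=\sum_i(D_iM)^2,\qquad \Gamma_0(M)=\sum_iE_i\big[(D_iM)^2\big],\qquad \Gamma_r=\frac{\Gamma_0+r\Sigma}{1+r}.
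$$

**Lemma 5 (Gradient bound).** *If $M$ is Hermitian, $\|M\|\le1$ and $0<r<1$, then*
$$
\Gamma_r(T_rM)\preceq\frac{r^2}{1-r^2}\big(1-(T_rM)^2\big).
$$

*Proof.* Put $S_i=E_i+rD_i$. For Hermitian $N$, direct expansion gives
$$
Q_i(N):=S_i(N^2)-(S_iN)^2=(1-r)\big(E_i[(D_iN)^2]+r(D_iN)^2\big).
$$
Writing $S_{<i}$ and $S_{>i}$ for the corresponding products, telescoping gives
$$
T_r(M^2)-(T_rM)^2=\sum_iS_{>i}\,Q_i(S_{<i}M).
$$
The map $S_{>i}$ commutes with $E_i$ and satisfies the Kadison–Schwarz inequality $S_{>i}(N^2)\succeq(S_{>i}N)^2$. Also $S_{>i}D_iS_{<i}M=D_iT_rM/r$. The sum therefore dominates $r^{-2}(1-r^2)\Gamma_r(T_rM)$. Finally, $T_r(M^2)\preceq1$. ∎

Let $\nabla M$ be the block column with entries
$$
\sqrt{\tfrac{\rho}{1+\rho}}\,D_iM\qquad\text{and}\qquad\tfrac1{2\sqrt{1+\rho}}(D_iM)\sigma,
$$
where $1\le i\le n$ and $\sigma$ is the identity or a Pauli matrix on qubit $i$. Then
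$$
(\nabla M)^*\nabla M=\Gamma_\rho(M),\qquad \tau[(\nabla M)^*\nabla N]=\tau(M\mathcal LN).
$$

Put $Z=V/v$. By Lemma 5 with $r=\rho$, the ordered singular values of $\nabla U/\rho$ are at most the corresponding eigenvalues of $Z$. Define the truncated square
$$
\psi_K(t)=\max_{0\le s\le K}(2st-s^2)=t^2-(t-K)_+^2\qquad(t\ge0).
$$
Von Neumann's trace inequality now shows that every Hermitian $G$ with $\|\nabla G\|\le K$ satisfies
$$
K\,\tau Z\ge\frac{\tau(G\mathcal LU)}\rho,\qquad
\tau\psi_K(Z)\ge\frac{2\tau(G\mathcal LU)}\rho-\tau(G\mathcal LG). \tag{10}
$$

## IV. Information Growth Across Channel Regimes

### A. High Correlation

**Proposition 6.** *If $v\le1/8$, then*
$$
\tau\phi(U)\le\phi(\rho)+\frac{m^2}{20}-0.015\,v^2(1-W_1).
$$

*Proof.* We apply (10) to three test observables.

First take $G=F^{=1}$. Here $\Gamma_\rho(G)=W_1\cdot1$, so
$$
\tau Z\ge\sqrt{W_1}. \tag{11}
$$

Next take $G=\frac32T_{2/3}F$. Each $D_iM$ is a sum of three terms $\sigma_a\otimes M_a$, so $\Sigma\preceq3\Gamma_0$. Since $4/9\le\rho/(1+\rho)\le1/2$, this implies
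$$
\Gamma_\rho\preceq\tfrac23\Gamma_0+\tfrac49\Sigma=\tfrac{10}9\Gamma_{2/3}.
$$
Lemma 5 then gives $\|\nabla G\|^2\le\frac{10}9\cdot\frac95=2$. Thus
$$
\tau Z\ge\sum_k\ell_kW_k,\qquad \tau\psi_{\sqrt2}(Z)\ge\sum_k\mu_kW_k,\qquad \tau Z^2=\sum_kn_kW_k, \tag{12}
$$
where the last relation is Parseval's identity and
$$
\ell_k=\frac k{\sqrt2}\Big(\frac{2\rho}3\Big)^{k-1},\quad
\mu_k=2k\Big(\frac{2\rho}3\Big)^{k-1}-k\Big(\frac49\Big)^{k-1},\quad
n_k=\frac{1-\rho^{2k}}{1-\rho^2}.
$$

Finally take
$$
G=\frac1\rho\sum_{k\ge1}\frac{U^{=k}}k=\frac1\rho\int_0^1(T_rU-m)\,\frac{dr}r .
$$
The inequality $\Gamma_0+\rho\Sigma\preceq(\Gamma_0+r\Sigma)/r$ and Lemma 5 give $\|\nabla T_rU\|^2\le r/[(1+\rho)(1-r)]$. Hence $\|\nabla G\|\le\pi/(\rho\sqrt{1+\rho})<9/4$, and
$$
\tau\psi_{9/4}(Z)\ge\frac{\operatorname{Var}U}{\rho^2}=1-\frac{v^2(\tau Z^2-1)+m^2}{\rho^2}. \tag{13}
$$

Put $\beta=\kappa(v)-2.79$. Lemma 13 in Appendix A shows that $0\le\beta v^2/\rho^2\le0.003$ and that, for $0\le t\le1/v$,
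$$
\frac2{v^2}\big(H(vt)-H(v)\big)\ge0.75(t^2-1)+2.38(t-1)+0.85\big(\psi_{\sqrt2}(t)-1\big)+\beta\big(\psi_{9/4}(t)-1\big). \tag{14}
$$
Evaluate (14) at $Z$, take the trace, and use (3), (12) and (13). With $a=0.75-\beta v^2/\rho^2\in[0.747,0.75]$, we obtain
$$
\frac2{v^2}\big(\phi(\rho)-\tau\phi(U)\big)+\frac{\beta m^2}{\rho^2}\ \ge\ J:=\sum_kp_kW_k+2.38(\tau Z-1),
$$
where $p_k=a(n_k-1)+0.85(\mu_k-1)$.

Here $p_0\ge-1.6$ and $p_1=0$. For $k\ge2$, the numbers $n_k,\mu_k,\ell_k$ increase with $\rho$. At $\rho^2=63/64$ they satisfy the following bounds.

| $k$ | $n_k\ge$ | $\mu_k\ge$ | $\ell_k\ge$ |
|---|---|---|---|
| $2$ | $1.984$ | $1.756$ | $0.935$ |
| $3,4,5$ | $2.95$ | $1.7$ | $0.67$ |
| $6,7$ | $5.77$ | $1.1$ | $0$ |
| $\ge8$ | $7.5$ | $0$ | $0$ |

Every row gives $p_k\ge1.37$ and $p_k+2.38(\ell_k-1)\ge1.2$.

If $W_1\ge5/8$, then (11) gives $\tau Z-1\ge-0.56(1-W_1)$, so
$$
J\ge1.37(1-W_1-m^2)-1.6m^2-1.34(1-W_1).
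$$
If $W_1\le5/8$, then $W_1\le\frac53(1-W_1)$, and the first bound in (12) gives
$$
J\ge1.2(1-W_1-m^2)-3.98m^2-0.7W_1 .
$$
In both cases $J\ge0.03(1-W_1)-5.2m^2$. Multiply by $v^2/2$ and note that $(5.2/64+0.003)/2<1/20$. ∎

### B. Intermediate Correlation

In this range we track a gap that spends only part of the credit $\phi(m)$:
$$
\widetilde\Delta(\rho)=\tau\phi(U)-\phi(\rho)-\tfrac57\,v\,m^2 .
$$

**Proposition 7.** *If $1/8\le v\le7/10$ and $\widetilde\Delta(\rho)\ge0$, then $\widetilde\Delta'(\rho)>0$.*

*Proof.* Suppose instead that $\widetilde\Delta'(\rho)\le0$. By (3) and (6),
$$
A(U)\le2(1-v)R(v)-\tfrac57\,m^2\rho^2/v .
$$
Let $w=2\sin(\Theta/2)$, so that $\tau w^2=2-2\tau V$. Lemma 4(b) applies. Combining it with the last bound and with $vR(v)=(1+v)H'(v)/2$ gives
$$
\tfrac12H'(v)(\tau w)^2\ge H'(v)(v-\tau V)+\tfrac57(1-v)m^2 .
$$
Put $b(y)=H(y)-H(v)-H'(v)(y-v)\ge0$ and $B=\tau b(V)$. The hypothesis $\widetilde\Delta\ge0$ says that $H'(v)(v-\tau V)\ge B+\frac57vm^2$. Therefore
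$$
\tfrac12H'(v)(\tau w)^2\ge B+\tfrac57m^2. \tag{15}
$$

On the other hand, Lemma 12 in Appendix A gives
$$
\sqrt{2+2v}\,|\tau w|\le2m+\sqrt{2.07B},\qquad H'(v)\le0.518(1+v).
$$
By Cauchy–Schwarz, the left side of (15) is at most
$$
\frac{0.518\,(5.6+2.07)}4\Big(B+\frac57m^2\Big)\le0.994\Big(B+\frac57m^2\Big).
$$
Hence $m=B=0$. Strict convexity of $H$ forces $V=v\cdot1$. Then $\operatorname{Var}U=\rho^2$, so $W_1=1$, a contradiction. ∎

### C. Small Correlation

**Proposition 8.** *Let $v\ge7/10$, that is, $\rho^2\le0.51$.*

*(a) If $m\ge3/8$, then $I_F(\rho)<\phi(\rho)$.*

*(b) If $m\le3/8$ and $I_F(\rho)\ge\phi(\rho)$, then $I_F'(\rho)>\phi'(\rho)$.*

*Proof.* (a) Put $a=\frac12\log3$ and $b=4\log\frac43$. The quadratic $(1-s)(a+bs)$ is tangent to $h$ at $s=1/2$ and agrees with it at $s=1$. Since $h'''<0$ on $(0,1)$, it lies below $h$ on $[0,1]$. Evaluate this inequality at $|U|$ and use $\tau|U|\ge\tau(FU)$:
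$$
\tau h(U)\ge\sum_k\big(a+(b-a)\rho^k-b\rho^{2k}\big)W_k .
$$
Take $\rho^2=0.51$, which is less than $(b-a)/b$. The coefficient of $W_k$ is $0$ for $k=0$, at least $a-0.158$ for $k=1$, and at least $a$ for $k\ge2$. Lemma 1 and $\phi(m)\ge m^2/2$ give
$$
I_F(\sqrt{0.51})\le\log2-\tfrac12m^2-a(1-m^2)+0.158(1-m)\le0.302-0.158m+0.05m^2 .
$$
This is below $0.25$ for $3/8\le m\le1$. By (8), $I_F(\rho)<\rho^2/2\le\phi(\rho)$ whenever $\rho^2\le0.51$.

(b) We assume $A(U)\le\rho g(\rho)$ and show that $I_F(\rho)<\phi(\rho)$. Put $x=\rho^2$ and $P=1-m^2-(\tau V)^2$.

We first claim that $P\le x$. By continuity, choose $|\theta|\le\pi/2$ so that $w=2\sin\frac{\Theta-\theta}2$ has trace zero. If $P>x$, then
$$
\tau\cos(\Theta-\theta)\le\sqrt{1-P}<v.
$$
Consequently $\operatorname{Var}w=2-2\tau\cos(\Theta-\theta)>2(1-v)$. Lemma 4(a) and (3) then give $A(U)>\rho g(\rho)$, which proves the claim.

Since $H''\ge1/3$ and $\operatorname{Var}V=P-\operatorname{Var}U$,
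$$
I_F(\rho)\le\Phi(m^2+P)-\Phi(m^2)-\tfrac16(P-\operatorname{Var}U).
$$
The right side increases with $P$, so we may replace $P$ by $x$. This gives
$$
I_F(\rho)-\phi(\rho)\le\big[\Phi(m^2+x)-\Phi(m^2)-\Phi(x)\big]-\tfrac16(x-\operatorname{Var}U). \tag{16}
$$
If $m=0$, the right side is negative because $W_1<1$.

Let $m>0$. The bracket divided by $xm^2$ is a power series in $x$ and $m^2$ with nonnegative coefficients. Its value at $x=0.51$, $m=3/8$ is below $0.29$ (Appendix B), so the bracket is at most $0.29xm^2$. Lemma 1 gives $\operatorname{Var}U\le x(1-m)+x^2(m-m^2)$, and hence
$$
x-\operatorname{Var}U\ge xm(1-x+xm)\ge xm(0.49+0.51m).
$$
Since $6\cdot0.29\,m<0.49+0.51m$ for $m\le3/8$, the right side of (16) is again negative. ∎

## V. Proof of the Main Theorem

**Theorem 9 (Quantum Courtade–Kumar inequality).** *For every $n\ge1$, every $0\le\rho\le1$ and every Hermitian $F$ on $n$ qubits with $\|F\|\le1$,*
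$$
\tau\phi(T_\rho F)-\phi(\tau F)\le\phi(\rho).
$$
*For $0<\rho<1$, equality holds if and only if $F$ is a dictator.*

Setting $\rho=1-2p$ and dividing by $\log2$ gives (1).

*Proof.* The cases $\rho\in\{0,1\}$ and $F=\pm1$ are immediate. Let $F$ be sharp, nonconstant and not a dictator. Replacing $F$ by $-F$ if necessary, we may assume $m\ge0$. Put $\rho_1=\sqrt{0.51}$ and $\rho_2=\sqrt{63/64}$.

On $[\rho_2,1)$, Proposition 6 gives $I_F<\phi$. It also gives $\widetilde\Delta(\rho_2)<0$, since $1/20<5/56$.

Suppose that $\widetilde\Delta\ge0$ somewhere in $[\rho_1,\rho_2]$. At the largest such point we would have $\widetilde\Delta=0$ and $\widetilde\Delta'\le0$, contradicting Proposition 7. Thus $\widetilde\Delta<0$ on this interval. There $\frac57vm^2\le m^2/2\le\phi(m)$, so $I_F<\phi$ as well.

On $(0,\rho_1]$, use Proposition 8(a) if $m\ge3/8$. Otherwise apply the same largest-point argument to $I_F-\phi$, using Proposition 8(b). This proves the theorem for sharp $F$.

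A general $F$ is a convex combination of sharp observables. Bob's marginal state does not depend on $F$, so joint convexity of relative entropy makes $I_F$ convex in $F$. The inequality follows.

If equality holds, every sharp observable in the combination is a dictator. Then $F=F^{=1}$ and $I_F=\tau\phi(\rho F)$. This equals $\phi(\rho)$ only if $F^2=1$, so $F$ is itself a dictator. ∎

## VI. Fermionic Noise

The proof never selects an influential coordinate. It therefore applies to a second system, whose extremizers can be spread evenly over all coordinates.

Let $\gamma_1,\dots,\gamma_{2n}$ be anticommuting Hermitian unitaries on $\mathbb C^{2^n}$. Their ordered products form a basis of the matrix algebra. The fermionic Ornstein–Uhlenbeck channel $T^{\mathrm f}_\rho$ multiplies each product of $k$ distinct generators by $\rho^k$.

**Theorem 10.** *For $0\le\rho\le1$ and Hermitian $F$ with $\|F\|\le1$,*
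$$
\tau\phi(T^{\mathrm f}_\rho F)-\phi(\tau F)\le\phi(\rho).
$$
*For $0<\rho<1$, equality holds if and only if $F=\sum_ia_i\gamma_i$ for a real unit vector $a$.*

*Proof.* Let $\sigma_i$ be the product of all generators other than $\gamma_i$, with a phase making it Hermitian. It anticommutes with $\gamma_i$ and commutes with the other generators. Put $E_iM=(M+\sigma_iM\sigma_i)/2$, so that $T^{\mathrm f}_\rho=\prod_i(E_i+\rho D_i)$. Grade matrices by degree in the generators. The qubit structure entered the proof of Theorem 9 only in the following places.

1. Identities (4) and (9) hold with $\frac14\sum_{\sigma_i}$ in place of $\frac18\sum_\sigma$. For (9), note that $[\sigma_i,\sum_jb_j\gamma_j]=2b_i\sigma_i\gamma_i$.
2. Here $\Sigma=\Gamma_0$, so $\Sigma\preceq3\Gamma_0$. We may take $\nabla M=(D_iM)_i$, and again $\Gamma_\rho(F^{=1})=W_1\cdot1$.
3. Lemma 1 follows from the automorphism that changes the sign of every generator.
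4. Inequality (7) for this semigroup is the fermionic logarithmic Sobolev inequality of Carlen and Lieb [17].
5. The sharp observables with $W_1=1$ are now exactly the unit combinations $\sum_ia_i\gamma_i$.

With these substitutions, Sections III–V apply unchanged. ∎

## VII. Conclusion

Under local depolarizing noise, measuring one qubit is the most informative way to extract one bit, and joint measurements give no advantage. The proof shows that the Courtade–Kumar inequality does not rest on monotonicity, influences or commutativity. Its main structural input is that degree-one observables have constant squared gradient.

This input fails in local dimension greater than two, so the qudit problem remains open here. We also do not treat compression to one qubit in place of one bit, a quantum Hellinger inequality, or the multibit conjecture of [2].

## Generative AI Disclosure

This paper was produced by an AI system, and its proofs have not been machine-checked. The numerical inputs are finitely many evaluations of elementary functions, each of which can be checked with a calculator.

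## Appendix A. Scalar Inequalities

The values of $\kappa$ used here are listed in Appendix B. Values of $H'$ and $H''$ follow from them by (2).

**Lemma 11 (Admissibility of the weights).** *In both cases of Lemma 4, $\eta\ge\eta_1$ on the stated interval.*

*Proof.* The function $\eta_1$ is convex and increasing, and $\eta_0(1)\ge1/(1-c)=\eta_1(1)$. From (2),
$$
|R'(v)|=\frac{1-H'(v)}{2v(1-v)} .
$$

(a) It suffices to show that $\eta_0(-1)\ge0=\eta_1(-1)$. This is equivalent to $H'(v)\ge2/(3-v)$. The left side is concave, the right side is convex, and they agree at $v=1$. At $v=0.7$ we have $H'(v)>0.877>2/2.3$.

(b) Since $R(0.06)<1.87<2/1.06$, we have $\eta_0(0.06)\ge\eta_1(0.06)$. By convexity, $\eta\ge\eta_0\ge\eta_1$ on $[0.06,1]$.

On $[0,0.06]$ it suffices to show that $\eta(0)\ge\eta_1(0.06)$. Here $\eta(0)=(c-\xi)/c^2$, where
$$
\xi=\frac{1-H'(v)}{2(1-v)}\cdot\frac{H(v)}{vH'(v)} .
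$$
The first factor is half the mean of $H''$ over $[v,1]$, so it decreases with $v$. By (F2),
$$
H(v)\le\int_0^vy\big(\kappa(v)+\log(v/y)\big)\,dy .
$$
The second factor is therefore at most $\frac12+\frac1{4\kappa(v)}$, which increases with $v$. Consequently:

- for $1/8\le v\le0.15$, we have $\xi\le0.222$ and $c\le0.785$;
- for $0.15\le v\le0.7$, we have $\xi\le0.251$ and $c\le0.752$.

For $c\ge1/2$ and $0\le\xi\le0.251$, the quantity $c+c^2/(c-\xi)$ increases in both variables. In both ranges it is below $1.882<2/1.06$. This is the required inequality. ∎

**Lemma 12 (The mean of the half-angle).** *Let $0<v\le0.7$, and let $b$ be as in Proposition 7. Then $H'(v)\le0.518(1+v)$. Moreover, for $|\alpha|\le\pi/2$,*
$$
\Big(2\sqrt{2+2v}\,\sin\frac\alpha2-2\sin\alpha\Big)^2\le2.07\,b(\cos\alpha).
$$

Applying the second bound to the eigenvalues of $\Theta$ and averaging gives the estimate for $\tau w$ used in Proposition 7.

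*Proof.* The tangent to the concave function $H'$ at $2/3$ gives
$$
H'(v)\le0.5114+0.5243v\le0.518(1+v).
$$

Put $y=\cos\alpha$, $e=\sqrt{2+2y}$ and $e_0=\sqrt{2+2v}$. Since $2\sin\alpha=2e\sin(\alpha/2)$, the left side of the second claim equals
$$
2(1-y)(e-e_0)^2=\frac{8(1-y)(y-v)^2}{(e+e_0)^2}.
$$
By Taylor's formula and convexity of $H''$,
$$
b(y)\ge\tfrac12H''\Big(\frac{2v+y}3\Big)(y-v)^2 .
$$
From (2), $H'''(z)=(3zH''(z)-1/z)/(1-z^2)$. The tangent to $H''$ at $1/2$ gives $H''(z)\ge1.33-1.28z$, so
$$
H''\Big(\frac{2v+y}3\Big)\ge\Big(1.33-\frac{2.56}3v\Big)(1-y).
$$
Also $(e+e_0)^2\ge4+2v+4\sqrt{1+v}\ge8+3.7v$ on $[0,0.7]$, by concavity.

The product $(8+3.7v)(1.33-2.56v/3)$ is concave and exceeds $7.75$ at both endpoints of $[0,0.7]$. The claim follows from $16/7.75<2.07$. ∎

**Lemma 13 (The high-correlation minorant).** *Let $0<v\le1/8$ and $\beta=\kappa(v)-2.79$. Then $0\le\beta v^2/\rho^2\le0.003$, and (14) holds.*

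*Proof.* By (F2) and $2.79<\kappa(1/8)<2.791$,
$$
0\le\beta\le0.001+\log\frac1{8v}.
$$
The first claim follows from $v^2\log\frac1{8v}\le\frac1{128\,\mathrm e}$ and $\rho^2\ge63/64$.

Let $\delta(t)$ be the left side of (14) minus the right side. Then $\delta(1)=0$ and
$$
\tfrac12\delta'(t)=t\big(\kappa(vt)-\kappa(v)\big)+1.19(t-1)+0.85(t-\sqrt2)_++\beta(t-9/4)_+ .
$$
For $t\le1$, (F2) bounds this above by $-t\log t+1.19(t-1)\le0$.

For $1\le t\le9/4$, (F2) bounds it below by
$$
-t\log t+1.19(t-1)+0.85(t-\sqrt2)_+ .
$$
This function is concave on each side of $\sqrt2$ and is nonnegative at $1$, $\sqrt2$ and $9/4$. Hence $\delta\ge0$ on $[0,9/4]$, and $\delta'(9/4)\ge0$.

On $[9/4,1/v]$ the derivative $\delta'$ is concave, because $H'$ is concave. It therefore changes sign at most once, from positive to negative. It remains to check $t=1/v$.

At that point, $v^2$ times the left side of (14) is $2\phi(\rho)>1.33$. Using $v^2(\psi_K(1/v)-1)\le2Kv(1-v)$ and $v\log\frac1{8v}\le\frac18-v$, we find that $v^2$ times the right side is at most
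$$
0.75+4.79v(1-v)+4.5\beta v\le1.3125+0.3v-4.79v^2<1.32 .
$$
Thus $\delta(1/v)>0$. ∎

## Appendix B. Fixed Constants

The following values of $\kappa(y)=\operatorname{arccosh}(1/y)/\sqrt{1-y^2}$ and of $\Phi$ are accurate to within $10^{-5}$.

| $y$ | $0.06$ | $1/8$ | $0.15$ | $1/2$ | $2/3$ | $0.7$ |
|---|---|---|---|---|---|---|
| $\kappa(y)$ | $3.51198$ | $2.79055$ | $2.61417$ | $1.52069$ | $1.29123$ | $1.25407$ |

| $x$ | $9/64$ | $0.51$ | $0.51+9/64$ | $63/64$ |
|---|---|---|---|---|
| $\Phi(x)$ | $0.07206$ | $0.28290$ | $0.37539$ | $0.66750$ |

In particular, at $x=0.51$ and $m=3/8$, the bracket in (16) is below $0.0205<0.29\,xm^2$.

## References

[1] T. A. Courtade and G. R. Kumar, "Which Boolean functions maximize mutual information on noisy inputs?" *IEEE Trans. Inf. Theory*, vol. 60, 2014.

[2] H. Mahdavifar and A. Beirami, "The most informative bit and beyond: A proof of the Courtade–Kumar conjecture and multibit extensions," arXiv:2609.26444.

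[3] V. K. Ky and T. Tran, "Dictators are most informative," arXiv:2609.24184.

[4] Z. Chen, A. Gohari, A. Javanmard, H. Lin, V. Mirrokni, C. Nair, and D. P. Woodruff, "A proof of the most informative Boolean function conjecture," arXiv:2609.24931.

[5] D. Kramer and M. Saglam, "On the most informative Boolean function under noise," arXiv:2611.05430.

[6] OpenAI, "Sharp binary-information contraction on the discrete cube," preprint, github.com/openai/math, 2026.

[7] OpenAI, "Hellinger contraction with arbitrary Boolean output bias," preprint, github.com/openai/math, 2026.

[8] L. Yu, "Noise stability on the hypercube: Order 7/8," arXiv:2611.00868.

[9] A. Montanaro and T. J. Osborne, "Quantum boolean functions," *Chicago J. Theoret. Comput. Sci.*, 2010.

[10] M. J. Kastoryano and K. Temme, "Quantum logarithmic Sobolev inequalities and rapid mixing," *J. Math. Phys.*, vol. 54, 2013.

[11] C. King, "Hypercontractivity for semigroups of unital qubit channels," *Commun. Math. Phys.*, vol. 328, 2014.

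[12] Z. Chen, A. Gohari, and C. Nair, "A differential equation approach to the most-informative Boolean function conjecture," 2025.

[13] M. Ledoux, "A simple analytic proof of an inequality by P. Buser," *Proc. Amer. Math. Soc.*, vol. 121, 1994.

[14] L. Ben Efraim and F. Lust-Piquard, "Poincaré type inequalities on the discrete cube and in the CAR algebra," *Probab. Theory Related Fields*, vol. 141, 2008.

[15] C. Rouzé, M. Wirth, and H. Zhang, "Quantum Talagrand, KKL and Friedgut's theorems and the learnability of quantum Boolean functions," *Commun. Math. Phys.*, vol. 405, 2024.

[16] F.-W. Fu, V. K. Wei, and R. W. Yeung, "On the minimum average distance of binary codes: Linear programming approach," *Discrete Appl. Math.*, vol. 111, 2001.

[17] E. A. Carlen and E. H. Lieb, "Optimal hypercontractivity for Fermi fields and related non-commutative integration inequalities," *Commun. Math. Phys.*, vol. 155, 1993.
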